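\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Arcs, joinable points and the spaces which carry non-trivial uniform algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\aff}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact metric space carries a non-trivial normal uniform algebra if and only if it contains an arc. For natural uniform algebras the role of arcs is taken by the generalised paths of shape theory. Every natural uniform algebra on a compact metric space contains all the continuous functions which are constant on generalised path components. In dimension one this is the only obstruction, and we classify the one-dimensional compact metric spaces which are character spaces of non-trivial, essential or antisymmetric uniform algebras. It follows that a compact plane set carries a non-trivial natural uniform algebra exactly when it is not totally disconnected, whereas in every dimension there are continua $X$ on which $C(X)$ is the only natural uniform algebra.
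\end{abstract}

\section{Introduction and motivation}

This paper is about how far the topology of a character space determines the uniform algebras which can live on it. By Shilov's idempotent theorem, the only natural uniform algebra on a totally disconnected compact space $X$ is $C(X)$. Gelfand \cite{Gelfand} asked whether the interval has the same property. Feinstein and Heath \cite{FH} asked whether every compact metric space without this property contains a Sierpi\'nski carpet. We shall identify the topological structure which a non-trivial algebra does force. The main conclusions, for a compact metric space $X$, are as follows.
\begin{itemize}
\item There is a non-trivial \emph{normal} uniform algebra on $X$ if and only if $X$ contains an arc.
\item If there is a non-trivial \emph{natural} uniform algebra on $X$, then two distinct points of $X$ are joinable, in the sense of Krasinkiewicz and Minc. The converse holds when $X$ is one-dimensional or lies in the plane.
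\item There are continua of every positive dimension on which all natural uniform algebras are trivial.
\end{itemize}
The obstructions are proved in Section \ref{obst} and the matching constructions in Section \ref{cons}. In Section \ref{class} we combine them into a classification, Theorem \ref{main}, which also covers Gleason parts, essential algebras and antisymmetric algebras.

\subsection{Uniform-algebraic background}

Throughout, $X$ is a non-empty compact metric space, $\norm\cdot$ is the supremum norm, and $\C^N$ has the maximum norm. A \emph{uniform algebra} on $X$ is a closed subalgebra $A$ of $C(X)$ which contains the constants and separates points. It is \emph{trivial} if $A=C(X)$, and \emph{natural} if each of its characters is evaluation at a point of $X$. It is \emph{normal} if, given two disjoint closed sets, some member of $A$ is $0$ on the first and $1$ on the second, and \emph{regular} if this holds whenever the second set is a point. Normal algebras are natural, and natural regular algebras are normal \cite[Theorems 27.2 and 27.3]{Stout}.

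The \emph{essential set} of $A$ is the smallest closed set $E$ such that $A$ contains all continuous functions vanishing on $E$; see \cite[Section 2.8]{Browder}. We call $A$ \emph{essential} if $E=X$, and \emph{antisymmetric} if its real-valued members are constant. For $a,b\in X$ we put
\[
\norm{a-b}_A=\sup\{|f(a)-f(b)|:f\in A,\ \norm f\le1\}.
\]
The points $a$ and $b$ lie in the same \emph{Gleason part} if $\norm{a-b}_A<2$. By the Weierstrass theorem, a real-valued member of $A$ is constant on each part.

We write $\widehat K$ for the polynomial hull of a compact set $K\subseteq\C^N$. We shall use the Oka--Weil theorem and the fact that $\widehat K$ has a base of neighbourhoods consisting of polynomial polyhedra; see \cite[Chapter III]{Gamelin}. In particular, any given neighbourhood of $\widehat K$ contains $\widehat L$ for all compact sets $L$ sufficiently close to $K$.

\subsection{A survey of topological conditions for non-triviality}

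If naturality is not required then the problem was settled by Rudin \cite{Rudin1,Rudin2}: the space $X$ carries a non-trivial uniform algebra precisely when it is uncountable.

Non-trivial natural algebras on one-dimensional spaces go back to Roth's Swiss cheese \cite{Roth}, and McKissick \cite{McK} found one which is normal. Feinstein and Heath \cite{FH} showed that such examples can be placed on the Sierpi\'nski carpet, and hence on every space containing it. They proposed the study of which properties a natural uniform algebra on a given space can have. Later, Feinstein and Izzo \cite{FI1} obtained an essential normal algebra on the disc. Izzo \cite{Izzo} constructed a non-trivial normal algebra on a one-dimensional space whose first \v Cech cohomology group vanishes. He asked whether natural algebras must be trivial on plane sets with empty interior and connected complement \cite[Question 1.9]{Izzo}.

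In the other direction, the known theorems make further assumptions on the algebra. Wilken \cite{Wilken} proved that strongly regular uniform algebras on $[0,1]$ are trivial. \v Cirka proved the same for algebras with dense squares on locally connected spaces (see \cite[Theorem 13.15 and Lemma 13.16]{Stout}). Gelfand's question is recorded as open, even for normal algebras, in \cite{FI2}. We know of no earlier example of a metric continuum with more than one point on which every natural, or even every normal, uniform algebra is trivial.

\subsection{Joinable points}

Homotopies of paths always fix the end points, and paths are concatenated from left to right. Every compact metric space is the limit of an inverse sequence of compact polyhedra. The following notion is due to Krasinkiewicz and Minc \cite{KM}; see also \cite{BDLM}.

\begin{dfn}
Let $X=\varprojlim P_n$, where the $P_n$ are compact polyhedra. Points $x=(x_n)$ and $y=(y_n)$ of $X$ are \emph{joinable} if there are paths $\alpha_n$ in $P_n$ from $x_n$ to $y_n$ such that, for every $n$, the image of $\alpha_{n+1}$ in $P_n$ is homotopic to $\alpha_n$.
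\end{dfn}

Such a sequence is called a generalised path. We recall why the choice of polyhedra does not matter.

\begin{prop}[\cite{KM}]\label{inv}
Joinability is independent of the inverse sequence, and continuous maps take joinable points to joinable points.
\end{prop}
\begin{proof}
Let $(\alpha_n)$ be as above, and let $g=(g_k)$ map $X$ continuously into a limit $\varprojlim Q_k$ of compact polyhedra. Give $X\sqcup P_1\sqcup P_2\sqcup\cdots$ its usual compact metrisable topology. In this topology $P_n$ converges to $X$, and the distance through which the map $P_{n+1}\to P_n$ moves points tends to zero. Since $Q_k$ is an absolute neighbourhood retract, $g_k$ extends continuously to a neighbourhood of $X$. For large $n$, adding short paths to the ends of $g_k\circ\alpha_n$ gives a path from $g_k(x)$ to $g_k(y)$. Sufficiently close paths in $Q_k$ with the same ends are homotopic. Hence the class $\beta_k$ of this path is eventually independent of $n$, and does not depend on the extension. The latter fact shows that $\beta_{k+1}$ projects to $\beta_k$. Taking $g$ to be the identity gives the first assertion.
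\end{proof}

Joinability is an equivalence relation, and points joined by a path are joinable. Any two points of a plane continuum are joinable: plane continua are pointed $1$-movable, and pointed $1$-movable continua are joinable (see \cite{KM} and \cite{BDLM}). This applies, for instance, to the pseudo-arc \cite{Bing}, a plane continuum which contains no arc.

\begin{ex}\label{sol}
Let $\Sigma$ be the dyadic solenoid, the inverse limit of copies of the unit circle under $z\mapsto z^2$. With $\xi=e^{2\pi i/3}$, the points $s_0=(1,1,\dots)$ and $s_1=(\xi,\bar\xi,\xi,\dots)$ are not joinable. Indeed, the changes of argument $t_n$ along the paths $\alpha_n$ would satisfy $t_n=2t_{n+1}$ and $e^{it_n}\in\{\xi,\bar\xi\}$ for all $n$, which is impossible.
\end{ex}

A \emph{graph} is a finite simplicial complex of dimension at most one. We shall need the following theorem of Freudenthal \cite{Fr}. For other facts from dimension theory we refer to \cite{Eng}.

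\begin{prop}\label{Freu}
A compact metric space of dimension at most one is the limit of an inverse sequence of graphs with continuous, surjective bonding maps.
\end{prop}

\section{Topological obstructions}\label{obst}

For an equivalence relation $\sim$ on $X$ and a real-valued $h\in C(X)$, put
\[
\osc_\sim(h)=\sup\{|h(x)-h(y)|:x\sim y\}.
\]
The aim of this section is the following theorem.

\begin{thm}\label{obstruction}
Let $A$ be a uniform algebra on $X$. Suppose either that $A$ is normal and $x\sim y$ means that $x$ and $y$ are joined by a path, or that $A$ is natural and $x\sim y$ means that $x$ and $y$ are joinable. Then:
\begin{itemize}
\item[(a)] $\dist(h,A)\le\frac12\osc_\sim(h)$ for every real-valued $h\in C(X)$;
\item[(b)] each Gleason part of $A$ lies in one equivalence class.
\end{itemize}
In particular, $A$ contains every continuous function which is constant on each equivalence class.
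\end{thm}

Shilov's theorem gives the last assertion with components in place of equivalence classes. Theorem \ref{obstruction} applies also to the uniform closure of the Gelfand transforms of any commutative unital Banach algebra with metrisable character space.

We shall deduce the theorem from the next proposition, in which $d_m(x,y)$ should be thought of as the cost of travelling from $x$ to $y$, measured at $m$ scales at once.

\begin{prop}\label{cost}
Let $A$ and $\sim$ be as in Theorem \ref{obstruction}, and let $\eps>0$. There are functions $d_m:X\times X\to[0,\infty]$ $(m\in\N)$, vanishing on the diagonal, with the following properties.
\begin{itemize}
\item[(i)] For each $m$ and each function $h:X\to[0,1]$, continuous or not, there is $f\in A$ with $|f-h_m|\le\eps$ on $X$, where
\[
h_m(x)=\inf_{y\in X}\big(h(y)+d_m(x,y)\big).
\]
\item[(ii)] If $m_k\to\infty$, $x^k\to x$, $y^k\to y$ and $d_{m_k}(x^k,y^k)\le1$ for all $k$, then $x\sim y$.
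\end{itemize}
\end{prop}

The function $f$ will be built from partitions of unity. It is classical that a uniform bound on these forces triviality \cite{BC}, but we have no such bound. The next lemma lets us manage without one: when partitions of unity are multiplied together, the error at the $n$th scale does not involve the norms at later scales.

\begin{lem}\label{tensor}
For $1\le n\le m$, let $I_n$ be a countable set with a distinguished element $o_n$, and let $t_n:I_n\to\C$ and $\rho_n:I_n\to[1,\infty)$ satisfy
\[
\sum_{i\in I_n}|t_n(i)|\rho_n(i)\le M_n,\qquad \sum_{i\in I_n}t_n(i)=1 .
\]
Put
\begin{equation}\label{eps}
\eps_n=\frac{\eps}{2^nM_1\cdots M_n}.
\end{equation}
Let $Q$ be a bounded function on $I_1\times\dots\times I_m$ which changes by at most $\eps_n\rho_n(i_n)$ whenever its $n$th argument $i_n$ is replaced by $o_n$. Then
\[
\Big|\sum_{i_1,\dots,i_m}Q(i_1,\dots,i_m)\,t_1(i_1)\cdots t_m(i_m)-Q(o_1,\dots,o_m)\Big|\le\eps .
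\]
\end{lem}
\begin{proof}
Write $Q(i_1,\dots,i_m)-Q(o_1,\dots,o_m)$ as the sum over $n$ of
\[
Q(i_1,\dots,i_n,o_{n+1},\dots,o_m)-Q(i_1,\dots,i_{n-1},o_n,\dots,o_m).
\]
Multiply by $t_1(i_1)\cdots t_m(i_m)$ and sum. The $n$th difference does not depend on $i_{n+1},\dots,i_m$, so summing over those variables gives a factor of exactly $1$. Its contribution therefore has modulus at most $\eps_nM_1\cdots M_n=2^{-n}\eps$.
\end{proof}

\subsection{Normal algebras}

\begin{proof}[Proof of Proposition \ref{cost} for normal algebras]
For each $n$, take a finite cover $\mathcal V_n$ of $X$ by open sets of diameter less than $1/n$. There are functions $\phi_{n,V}\in A$ $(V\in\mathcal V_n)$ with sum $1$ such that $\phi_{n,V}$ vanishes outside $V$. To see this, enumerate the cover as $(V^j)$, choose closed sets $E^j\subseteq V^j$ which cover $X$, and take $g_j\in A$ equal to $1$ on $E^j$ and $0$ outside $V^j$; the functions $g_j\prod_{i<j}(1-g_i)$ will do. Put $M_n=\sum_V\norm{\phi_{n,V}}$ and define $\eps_n$ by (\ref{eps}).

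Fix $m$. A \emph{state} is a tuple $\mathbf V=(V_1,\dots,V_m)$, with $V_n\in\mathcal V_n$, for which $[\mathbf V]:=V_1\cap\dots\cap V_m$ is non-empty. A \emph{step of type $n$} leads from a state $\mathbf V$ to a state $\mathbf V'$ which differs from it only in the $n$th entry and satisfies $[\mathbf V]\cap[\mathbf V']\ne\emptyset$. Such a step costs $\eps_n$. Let $c(\mathbf V,y)$ be the least total cost of a sequence of steps from $\mathbf V$ to a state $\mathbf W$ with $y\in[\mathbf W]$, or $\infty$ if there is no such sequence. Define
\[
d_m(x,y)=\min\{c(\mathbf V,y):x\in[\mathbf V]\}.
\]

To prove (i), put $Q(\mathbf V)=\inf_y(h(y)+c(\mathbf V,y))\in[0,1]$ and
\[
f=\sum_{\mathbf V}Q(\mathbf V)\,\phi_{1,V_1}\cdots\phi_{m,V_m}\in A .
\]
Given $x\in X$, let $I_n=\{V\in\mathcal V_n:x\in V\}$. Every member of $I_1\times\dots\times I_m$ is a state, and only these states contribute to $f(x)$. Within this product, changing the $n$th entry changes $Q$ by at most $\eps_n$. The minimum of $Q$ on the product is $h_m(x)$; let it be attained at $(o_1,\dots,o_m)$. Lemma \ref{tensor}, with $\rho_n=1$, gives $|f(x)-h_m(x)|\le\eps$.

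To prove (ii), choose for each $k$ a sequence of steps realising $d_{m_k}(x^k,y^k)$. For $t\in[0,1]$, let $\mathbf V$ be the last state in this sequence which is reached at total cost at most $t$, and pick $\gamma_k(t)\in[\mathbf V]$. Then $\gamma_k(0)$ and $\gamma_k(1)$ are within $1/m_k$ of $x^k$ and $y^k$, respectively. Suppose that $n\le m_k$ and $|s-t|\le\eps_n$. At most one step of type $n$ occurs between the states belonging to $s$ and $t$, so their $n$th entries intersect. Thus $\gamma_k(s)$ and $\gamma_k(t)$ are within $2/n$ of each other. A cluster point of $(\gamma_k)$ in the compact product space $X^{[0,1]}$ satisfies this estimate for every $n$, and so is a continuous path from $x$ to $y$.
\end{proof}

\subsection{Natural algebras}

A natural algebra need not contain partitions of unity. As a substitute we use holomorphic partitions of unity over the sheets of a universal covering.

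Let $\Omega\subseteq\C^n$ be open, with finitely many components, and choose a base point in each component. For $z\in\Omega$, let $I(z)$ be the set of homotopy classes of paths in $\Omega$ from $z$ to the base point of its component. The sets $I(z)$ are the fibres of a covering $\widetilde\Omega\to\Omega$, which is universal over each component.

The fundamental group $\Gamma$ of each component is countable. Give its $j$th element and the inverse of that element weight $j$, and let $|\lambda|$ be the least total weight of a word representing $\lambda\in\Gamma$. Then $|1|=0$, $|\lambda^{-1}|=|\lambda|$ and $|\lambda\lambda'|\le|\lambda|+|\lambda'|$, and only finitely many elements have length below any given bound. Let $B(\Gamma)$ be the Banach space of functions $s:\Gamma\to\C$ for which the norm $\sum_\lambda|s(\lambda)|(1+|\lambda|)$ is finite.

We use Bungart's version of Cartan's Theorem B \cite{Bungart} (see also \cite{Leiterer}): \emph{the sheaf of holomorphic sections of a holomorphic Banach vector bundle over a Stein manifold has vanishing first cohomology.} Applying it to weighted sequence spaces on coverings is a technique of Brudnyi \cite{Brudnyi}, and the next lemma is an instance of that technique. For Riemann surfaces, compare \cite{Forelli}.

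\begin{lem}\label{theta}
If $\Omega$ is Stein, then there is a holomorphic function $\theta$ on $\widetilde\Omega$ such that:
\begin{itemize}
\item[(i)] for each continuous section $\tau$ of $\widetilde\Omega$ over a ball in $\Omega$, the map $z\mapsto(\theta(\tau(z)\lambda))_{\lambda\in\Gamma}$ is holomorphic with values in $B(\Gamma)$;
\item[(ii)] $\sum_{\sigma\in I(z)}\theta(\sigma)=1$ for all $z\in\Omega$.
\end{itemize}
\end{lem}
\begin{proof}
We may assume that $\Omega$ is connected. Cover it by balls $U_j$ with continuous sections $\tau_j$. For $z\in U_j$, let $E_z$ be the space of functions on $I(z)$ which belong to $B(\Gamma)$ under the identification $\lambda\mapsto\tau_j(z)\lambda$. On $U_j\cap U_k$ the two identifications differ by a fixed left translation, which is a bounded, invertible operator on $B(\Gamma)$ preserving sums. Thus the $E_z$ form a holomorphic Banach vector bundle $E$, and the functions with sum zero form another such bundle, $E^0$.

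Let $e_j(z)\in E_z$ be the indicator function of $\{\tau_j(z)\}$. The differences $e_j-e_k$ form a holomorphic cocycle in $E^0$. By Bungart's theorem, $e_j-e_k=r_j-r_k$ for some holomorphic sections $r_j$ of $E^0$ over $U_j$. The sections $e_j-r_j$ combine to give a global section of $E$ with sum $1$, and this is $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cost} for natural algebras]
Since $A$ is separable, it has a sequence of generators $f_1,f_2,\dots$. For $x\in X$ write $x_n=(f_1(x),\dots,f_n(x))$, and let $K_n$ be the polynomial hull of $\{x_n:x\in X\}$. The coordinate projection $\pi:\C^{n+1}\to\C^n$ maps $K_{n+1}$ into $K_n$. We may therefore choose, inductively, Stein open sets $\Omega_n$ with finitely many components and compact polyhedra $P_n$ such that
\[
K_n\subseteq\operatorname{int}P_n\subseteq P_n\subseteq\Omega_n,\qquad \pi(\Omega_{n+1})\subseteq P_n,
\]
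and every point of $\Omega_n$ is within $1/n$ of $K_n$. If $(z_n)\in\varprojlim P_n$, then $z_n$ is within $1/m$ of $K_n$ for all $m\ge n$. Hence $z_n\in K_n$ for all $n$, and $(z_n)$ defines a character on $A$. Since $A$ is natural, $x\mapsto(x_n)$ is a homeomorphism of $X$ onto $\varprojlim P_n$.

Let $I_n(z)$ and $\theta_n$ be the objects constructed above for $\Omega_n$. Choose a compact set $L_n\subseteq\widetilde\Omega_n$ whose projection contains $K_n$, and for each $x\in X$ choose $o_n(x)\in L_n\cap I_n(x_n)$. By Lemma \ref{theta}(i) and the compactness of $L_n$, there is a constant $M_n$ with
\[
\sum_{\sigma\in I_n(x_n)}|\theta_n(\sigma)|\big(1+|o_n(x)^{-1}\sigma|\big)\le M_n\qquad(x\in X).
\]
Define $\eps_n$ by (\ref{eps}).

Fix $m$. For a point $z$ or a path $\alpha$ in $\Omega_m$, and $n\le m$, write $z_n$ or $\alpha_n$ for its projection into $\Omega_n$. Put
\[
d_m(x,y)=\inf_\alpha\sum_{n=1}^m\eps_n\,|o_n(x)^{-1}\alpha_n\,o_n(y)|,
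\]
where $\alpha$ runs over the paths in $\Omega_m$ from $x_m$ to $y_m$, and $\inf\emptyset=\infty$.

We prove (i). For $z\in\Omega_m$ and $\sigma_n\in I_n(z_n)$ $(n\le m)$, let
\[
Q(z;\sigma_1,\dots,\sigma_m)=\min\Big\{1,\ \inf_{y,\alpha}\Big(h(y)+\sum_{n=1}^m\eps_n\,|\sigma_n^{-1}\alpha_n\,o_n(y)|\Big)\Big\},
\]
where $y\in X$ and $\alpha$ is a path in $\Omega_m$ from $z$ to $y_m$. Define
\[
g(z)=\sum_{\sigma_1,\dots,\sigma_m}Q(z;\sigma_1,\dots,\sigma_m)\,\theta_1(\sigma_1)\cdots\theta_m(\sigma_m).
\]
If $\beta$ is a path in $\Omega_m$ from $z'$ to $z$, then the substitution $\alpha\mapsto\beta\alpha$ shows that
\[
Q(z';\beta_1\sigma_1,\dots,\beta_m\sigma_m)=Q(z;\sigma_1,\dots,\sigma_m).
\]
Near a given point of $\Omega_m$, write $\sigma_n=\tau_n(z_n)\lambda_n$, with $\tau_n$ a continuous local section of $\widetilde\Omega_n$. The last identity says that $Q$ then depends only on $\lambda_1,\dots,\lambda_m$. Locally, therefore, $g$ is a fixed bounded multilinear form applied to the holomorphic maps of Lemma \ref{theta}(i). So $g$ is holomorphic on $\Omega_m$, and by the Oka--Weil theorem the function $f(x)=g(x_m)$ belongs to $A$.

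Now fix $x\in X$. We have $Q(x_m;o_1(x),\dots,o_m(x))=h_m(x)$. Replacing $\sigma_n$ by $o_n(x)$ changes $Q(x_m;\sigma_1,\dots,\sigma_m)$ by at most $\eps_n|o_n(x)^{-1}\sigma_n|$. Lemma \ref{tensor} gives $|f(x)-h_m(x)|\le\eps$.

We prove (ii). Choose paths $\alpha^k$ in $\Omega_{m_k}$ for which the sum in the definition of $d_{m_k}(x^k,y^k)$ is at most $2$. For fixed $n$, the classes $o_n(x^k)^{-1}\alpha^k_n\,o_n(y^k)$ have length at most $2/\eps_n$, and so lie in a finite set. Passing to a diagonal subsequence, we may suppose that, for each $n$, they are eventually equal to one class $\lambda_n$, and that
\[
o_n(x^k)\to\sigma_n\in I_n(x_n),\qquad o_n(y^k)\to\tau_n\in I_n(y_n).
\]
With square brackets denoting line segments, it follows that for all large $k$ the path
\[
[x_n,x^k_n]\;\alpha^k_n\;[y^k_n,y_n]
\]
lies in $\Omega_n$ and belongs to the class $\beta_n:=\sigma_n\lambda_n\tau_n^{-1}$. Since $\pi$ is linear, it maps $\beta_{n+1}$ to $\beta_n$. Finally, let $\beta'_n$ be the image of $\beta_{n+1}$ under $\pi:\Omega_{n+1}\to P_n$. The class $\beta'_{n+1}$ becomes $\beta_{n+1}$ in $\Omega_{n+1}$, and so it projects to $\beta'_n$ in $P_n$. Hence $x$ and $y$ are joinable.
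\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Let $\eps>0$ and take $(d_m)$ from Proposition \ref{cost}.

(a) We may assume that $0\le h\le1$. Put
\[
\omega_m=\sup\{h(x)-h(y):d_m(x,y)\le1\}.
\]
Then $h-\omega_m\le h_m\le h$, so the function $f$ given by (i) satisfies
\[
\norm{h-(f+\omega_m/2)}\le\eps+\omega_m/2.
\]
By (ii) and compactness, $\limsup_m\omega_m\le\osc_\sim(h)$. This proves (a).

(b) Suppose that $a\not\sim b$. By (ii), $d_m(b,a)>1$ for some $m$. Let $h$ be $0$ at $a$ and $1$ elsewhere. Then $0\le h_m\le1$, $h_m(a)=0$ and $h_m(b)=1$. With $f$ as in (i), the function $2f-1$ has norm at most $1+2\eps$, and its values at $a$ and $b$ differ by at least $2-4\eps$. As $\eps$ is arbitrary, $\norm{a-b}_A=2$.
\end{proof}

\section{Construction of non-trivial algebras}\label{cons}

We now prove the following converse.

\begin{thm}\label{construction}
Let $(a_k,b_k)$ $(k\in\N)$ be pairs of points of $X$ with $a_k\ne b_k$, and let $c>0$. Suppose that either
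\begin{itemize}
\item[(a)] each $a_k$ is joined to $b_k$ by a path, or
\item[(b)] $\dim X\le1$ and each $a_k$ is joinable to $b_k$.
\end{itemize}
Then there is a natural uniform algebra $A$ on $X$ such that $\norm{a_k-b_k}_A<2$ for all $k$, and $\norm{a_1-b_1}_A\le c$. In case (a), $A$ may be taken to be normal.
\end{thm}

As in \cite{Cole} and \cite{Izzo}, we add generators in stages while preserving an inequality which prevents triviality. Here the space is prescribed, and the inequality comes from the uniqueness of analytic continuation along space-filling paths. That such paths must occur in any example on the interval was already known; see \cite[Section 4.3]{Dawson}.

\subsection{Cells, strings and fillings}

Write $\aff S$ for the complex affine hull of a set $S\subseteq\C^N$. A \emph{cell} is a compact convex set $C\subseteq\C^N$ whose interior $C^\circ$ relative to $\aff C$ is non-empty. Single points are cells.

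\begin{dfn}
A \emph{string} $\mathbf C=(p;C_1,\dots,C_r;q)$ consists of cells with $C_i^\circ\cap C_{i+1}^\circ\ne\emptyset$ and points $p\in C_1^\circ$, $q\in C_r^\circ$. For $\eta\ge0$, a family of holomorphic functions $g_i$ on the sets $C_i^\circ$ is \emph{$\eta$-admissible} if $|g_i|\le1$ and $|g_i-g_{i+1}|\le\eta$ on $C_i^\circ\cap C_{i+1}^\circ$. Let $\kappa_\eta(\mathbf C)$ be the supremum of $|g_1(p)-g_r(q)|$ over all such families. We omit $\eta$ when it is $0$.
\end{dfn}

\begin{lem}\label{montel}
For every string, $\kappa(\mathbf C)<2$, and $\kappa_\eta(\mathbf C)\to\kappa(\mathbf C)$ as $\eta\to0$.
\end{lem}
\begin{proof}
By Montel's theorem, a sequence of $\eta_k$-admissible families with $\eta_k\to0$ has a subsequence converging locally uniformly to an admissible family. This gives the limit, and shows that $\kappa(\mathbf C)$ is attained. If it were $2$, an extremal family would have $|g_1(p)|=1$. By the maximum principle, $g_1,\dots,g_r$ would in turn all equal the constant $g_1(p)$, which is a contradiction.
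\end{proof}

We shall use the following \emph{gluing principle}. Let $\mathcal E\to T$ be a local homeomorphism of Hausdorff spaces. Suppose that two continuous sections are defined on compact sets with connected intersection, and agree at one point. Then they agree on the whole intersection, and so define a continuous section on the union. This applies to the space $\mathcal O_L$ of germs of holomorphic functions on a complex affine space $L$, and to its pull-backs. An \emph{analytic continuation in $L$} along a path is a continuous lift of the path to $\mathcal O_L$.

\begin{dfn}
A \emph{filling} of a cell $C$ is a path $\gamma$ with image $C$ such that:
\begin{itemize}
\item[(F1)] $\aff{\gamma(J)}=\aff C$ for each non-degenerate interval $J$;
\item[(F2)] for each analytic continuation $(g_t)$ in $\aff C$ along $\gamma$, there is a holomorphic function on $C^\circ$ whose germ at $\gamma(t)$ is $g_t$ whenever $\gamma(t)\in C^\circ$.
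\end{itemize}
\end{dfn}

\begin{lem}\label{fill}
Any two points $p,q$ of a cell $C$ are the ends of a filling of $C$.
\end{lem}
\begin{proof}
We may assume that $\aff C=\C^d$ with $d\ge1$. To each closed triadic interval $J\subseteq[0,1]$ we assign a compact convex set $C_J$ with non-empty interior, and we define $\gamma$ at the ends of $J$, with values in $C_J$. Begin with $C_{[0,1]}=C$, $\gamma(0)=p$ and $\gamma(1)=q$.

Given $C_J$, cut it into two closed halves by the hyperplane which bisects the range on $C_J$ of one real coordinate. The $2d$ coordinates are used cyclically in successive generations. To the first third of $J$ assign a half containing $\gamma(\min J)$, to the middle third the other half, and to the last third a half containing $\gamma(\max J)$. At the two new end points, let $\gamma$ take a value common to both halves. The diameters of the sets $C_J$ tend uniformly to zero with the length of $J$. Hence $\gamma$ extends to a continuous path with $\gamma(J)=C_J$ for every triadic $J$. This gives (F1).

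Let $(g_t)$ be an analytic continuation along $\gamma$. We claim that for each triadic $J$ there is a continuous section $s_J$ of $\mathcal O_{\C^d}$ over $C_J$ with $g_t=s_J(\gamma(t))$ for $t\in J$. By compactness this holds for all sufficiently short $J$. If it holds for the three thirds of $J$, then two applications of the gluing principle give it for $J$, because the intersections involved are convex. So it holds for $[0,1]$, and (F2) follows.
\end{proof}

Let $G$ be a graph. A continuous map $F:G\to\C^N$ is \emph{cellular} if its restriction to each edge $e$ is a filling of a cell $F(e)$, with both ends in $F(e)^\circ$. An edge path $\alpha=(e_1,\dots,e_r)$ from a vertex $a$ to a vertex $b$ then gives a string
\[
F[\alpha]=(F(a);F(e_1),\dots,F(e_r);F(b)),
\]
and every polynomial $P$ satisfies
\begin{equation}\label{poly}
|P(F(a))-P(F(b))|\le\kappa(F[\alpha])\,\norm{P\circ F}.
\end{equation}
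An edge path is \emph{reduced} if it never immediately retraces an edge. The next lemma replaces a string by one with small cells, without increasing $\kappa$.

\begin{lem}\label{refine}
Let $F:G\to\C^N$ be cellular, and let $\alpha$ be a reduced edge path with distinct ends $a$ and $b$. Let $\beta$ be a path in $G$ from $a$ to $b$, whose domain is divided into consecutive closed intervals $J_1,\dots,J_r$. Let $D_i$ be cells with $F(\beta(J_i))\subseteq D_i^\circ$. Suppose that either
\begin{itemize}
\item[(a)] $\beta=\alpha$, and each $\beta(J_i)$ lies in an edge $e$ with $\aff{D_i}=\aff{F(e)}$, or
\item[(b)] $\beta$ is homotopic to $\alpha$, and $\aff{D_i}=\C^N$ for all $i$.
\end{itemize}
Then the string $\mathbf D=(F(a);D_1,\dots,D_r;F(b))$ satisfies $\kappa(\mathbf D)\le\kappa(F[\alpha])$.
\end{lem}
\begin{proof}
Let $C_1,\dots,C_s$ be the cells of $F[\alpha]$, and let $(g_i)$ be admissible for $\mathbf D$. We claim that there are analytic continuations in $\aff{C_j}$ along the $j$th piece of $F\circ\alpha$, for $1\le j\le s$, such that: all their values have modulus at most $1$; at each junction the two germs agree on $\aff{C_j}\cap\aff{C_{j+1}}$; and the first and last values are $g_1(F(a))$ and $g_r(F(b))$.

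In case (a), the germs of the functions $g_i$ have these properties.

In case (b), those germs form an analytic continuation in $\C^N$ along $F\circ\beta$. Lift $\beta$ to a path $\tilde\beta$ in the universal covering tree $T$ of its component of $G$, and let $\mathcal E\to T$ be the pull-back of $\mathcal O_{\C^N}$. The continuation is a lift of $\tilde\beta$ to $\mathcal E$. On each sufficiently short closed interval $J$, it is given by a section of $\mathcal E$ over $\tilde\beta(J)$. Two connected subsets of a tree have connected intersection. By applying the gluing principle to these intervals in order, we see that the whole continuation is given by one section over the image of $\tilde\beta$. This image contains the arc between the ends of $\tilde\beta$, and that arc is a lift of $\alpha$. We obtain an analytic continuation along $F\circ\alpha$ which consists of germs of the $g_i$ and has the same first and last germs. Restricting its germs to the spaces $\aff{C_j}$ proves the claim.

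By (F2), the continuations in the claim define holomorphic functions on the sets $C_j^\circ$, bounded by $1$. Consecutive functions agree near a point of $C_j^\circ\cap C_{j+1}^\circ$. This set is convex and open in $\aff{C_j}\cap\aff{C_{j+1}}$, so they agree on all of it. Thus they are admissible for $F[\alpha]$, and $|g_1(F(a))-g_r(F(b))|\le\kappa(F[\alpha])$.
\end{proof}

Next we pull the small cells apart by adding coordinates. Suppose that $H:G\to\C^N$ is continuous, and that for each edge $e$ we have a cell $D_e$ with $H(e)\subseteq D_e^\circ$. For an edge path $\alpha=(e_1,\dots,e_r)$ from $a$ to $b$ we write
\[
\mathbf D[\alpha]=(H(a);D_{e_1},\dots,D_{e_r};H(b)).
\]
The \emph{star} of a vertex consists of that vertex and the closed edges containing it.

\begin{lem}\label{separate}
In this situation, let $V$ be the vertex set, and suppose that each $D_e$ has diameter less than $\delta$. Let finitely many edge paths $\alpha_k$ and numbers $c_k>\kappa(\mathbf D[\alpha_k])$ be given. Then there is a cellular map $F=(H',w):G\to\C^N\times\C^V$ such that:
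\begin{itemize}
\item[(i)] $H'=H$ on $V$, and $H'(e)=D_e$ for each edge $e$;
\item[(ii)] $\sum_vw_v=1$, and $w_v$ vanishes outside the star of $v$;
\item[(iii)] every point of $\widehat{F(G)}$ is at distance at most $\delta$ from $F(G)$;
\item[(iv)] $\kappa(F[\alpha_k])<c_k$ for each $k$.
\end{itemize}
\end{lem}
\begin{proof}
Let $(\mathbf 1_v)$ be the standard basis of $\C^V$, orient the edges, and let $R>1$. For an edge $e$ from $u$ to $v$ put
\[
\Delta_e=\{(1-\zeta)\mathbf 1_u+\zeta\mathbf 1_v:|\zeta|\le R\}.
\]
Set $F(v)=(H(v),\mathbf 1_v)$ for $v\in V$. By Lemma \ref{fill} we may extend $F$ over each edge $e$ as a filling of the cell $D_e\times\Delta_e$. Then $F$ is cellular, and (i) and (ii) hold.

Let $(z,\omega)\in\widehat{F(G)}$. The following relations hold on $F(G)$, and therefore on its hull: $\sum_vw_v=1$; $w_uw_v=0$ for distinct non-adjacent $u,v$; and the product of any three distinct coordinates of $w$ is zero. So either $\omega=\mathbf 1_v$ for some $v$, or $\omega=(1-\zeta)\mathbf 1_u+\zeta\mathbf 1_v$ for an edge from $u$ to $v$ and some $\zeta\ne0,1$. In the second case, the inequalities $|w_uw_v^l|\le(R+1)R^l$ $(l\in\N)$ on $G$ imply that $|\zeta|\le R$. In both cases, therefore, $\omega_v\ne0$ and $(H(v),\omega)\in F(G)$. For each $j\le N$ we also have
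\[
|w_v\,(H'_j-H_j(v))^l|\le(R+1)\delta^l\qquad(l\in\N)
\]
on $G$, whence $|z_j-H_j(v)|\le\delta$. This proves (iii).

Let $\alpha$ be an edge path with vertices $v_0,\dots,v_r$ and edges $e_1,\dots,e_r$, and let $(g_i)$ be admissible for $F[\alpha]$. By Schwarz's lemma on $\Delta_{e_i}$,
\[
|g_i(z,\mathbf 1_{v_i})-g_i(z,\mathbf 1_{v_{i-1}})|\le2/R\qquad(z\in D_{e_i}^\circ).
\]
Also $g_i(z,\mathbf 1_{v_i})=g_{i+1}(z,\mathbf 1_{v_i})$ for $z\in D_{e_i}^\circ\cap D_{e_{i+1}}^\circ$. Hence the functions $g_i(\cdot,\mathbf 1_{v_{i-1}})$ are $(2/R)$-admissible for $\mathbf D[\alpha]$, and
\[
\kappa(F[\alpha])\le\kappa_{2/R}(\mathbf D[\alpha])+2/R .
\]
By Lemma \ref{montel}, (iv) holds when $R$ is large enough.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{construction}]
\emph{The graphs.} In case (a) we choose graphs $G_1\subseteq G_2\subseteq\cdots$, topologically embedded in $X$, such that $a_n$ and $b_n$ lie in one component of $G_n$. To obtain $G_n$ from $G_{n-1}$ (where $G_0=\emptyset$), first add the points $a_n$ and $b_n$, and take an arc in $X$ from $a_n$ to $b_n$. If these points lie in different components of the graph, adjoin the subarc which runs from the last point of the arc in the component of $a_n$ to the next point of the arc in the graph. This reduces the number of components, so finitely many repetitions suffice. Let $\alpha_n$ be an arc in $G_n$ from $a_n$ to $b_n$, and put $\alpha_{k,n}=\alpha_k$ for $k\le n$.

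In case (b), write $X=\varprojlim G_n$ as in Proposition \ref{Freu}, with surjective projections $p_n:X\to G_n$. After passing to a subsequence, the fibres of $p_n$ have diameter less than $1/n$, and $p_n(a_k)\ne p_n(b_k)$ for $k\le n$. Since $a_k$ and $b_k$ are joinable, there are reduced paths $\alpha_{k,n}$ in $G_n$ from $p_n(a_k)$ to $p_n(b_k)$, for $n\ge k$, such that the image of $\alpha_{k,n+1}$ in $G_n$ is homotopic to $\alpha_{k,n}$.

The graph $G_n$ will be subdivided at stage $n$. We always arrange that the $\alpha_{k,n}$ are edge paths and, in case (a), that the vertices of $G_{n-1}$ are vertices of $G_n$.

\medskip
\emph{What is to be constructed.} Starting with $N_0=0$ and the map $F_0:X\to\C^0$, we construct integers $N_n>N_{n-1}$ and continuous maps $F_n:X\to\C^{N_n}$. Call a continuous map $\Phi:X\to\C^{N_n}$ \emph{$n$-good} if:
\begin{itemize}
\item[(G1)] its fibres have diameter less than $1/n$;
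\item[(G2)] each point of $\widehat{\Phi(X)}$ is at distance less than $1/n$ from $\Phi(X)$;
\item[(G3)] its coordinates with index greater than $N_{n-1}$ have no common zero.
\end{itemize}
The $n$-good maps form an open set for the uniform norm. We shall also choose numbers $\delta_n>0$ and $c_n<2$, with $c_1\le c$, so that the following hold for all $n\ge1$.
\begin{itemize}
\item[(1)] $F_n$ is $n$-good, and its first $N_{n-1}$ coordinates differ from those of $F_{n-1}$ by at most $\delta_n$.
\item[(2)] There is a cellular map $F_n^*$ on $G_n$ with $\kappa(F_n^*[\alpha_{k,n}])<c_k$ for $k\le n$. In case (a), $F_n^*=F_n|_{G_n}$; in case (b), $F_n=F_n^*\circ p_n$.
\item[(3)] In case (a), if $m\le n$ and $N_{m-1}<j\le N_m$, then the closed support of the $j$th coordinate of $F_n$ lies in an open set $O_j$ of diameter less than $1/m$, chosen at stage $m$.
\end{itemize}

\medskip
\emph{Stage $n$.} Choose $\delta_n<1/n$. If $n>1$, require also that $\delta_n\le\delta_{n-1}/2$ and that every map at distance at most $2\delta_n$ from $F_{n-1}$ is $(n-1)$-good. Define $H:G_n\to\C^{N_{n-1}}$ to be $F_{n-1}|_{G_n}$ in case (a), and the bonding map $G_n\to G_{n-1}$ followed by $F_{n-1}^*$ in case (b). For $n=1$, it is the map to the point $\C^0$.

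Subdivide $G_n$ so finely that each set $H(e)$ lies in the interior of a closed polydisc $B_e$ of diameter less than $\delta_n$. In case (a), require also that the stars have diameter less than $1/n$, and that each edge which meets the support of the $j$th coordinate of $F_{n-1}$ lies in $O_j$; put $D_e=B_e\cap\aff{H(e)}$. In case (b), require that the inverse images of the stars under $p_n$ have diameter less than $1/n$; put $D_e=B_e$.

For $k<n$, Lemma \ref{refine} gives
\[
\kappa(\mathbf D[\alpha_{k,n}])\le\kappa(F_{n-1}^*[\alpha_{k,n-1}])<c_k;
\]
in case (a), its hypothesis on affine hulls holds by (F1). By Lemma \ref{montel} we may choose $c_n$ with $\kappa(\mathbf D[\alpha_{n,n}])<c_n<2$. When $n=1$ all the cells are points and $\kappa=0$, so we may take $c_1\le c$. Let $(H',w)$ be the cellular map given by Lemma \ref{separate}. Note that $\norm{H'-H}\le\delta_n$.

In case (b), put $F_n^*=(H',w)$ and $F_n=F_n^*\circ p_n$. Part (ii) of Lemma \ref{separate} gives (G1) and (G3). Since $p_n$ is onto, part (iii) gives (G2). This completes the stage in case (b).

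In case (a) we must extend $(H',w)$ to $X$. If an edge $e$ misses the support of the $j$th coordinate of $F_{n-1}$, then that coordinate vanishes on $\aff{H(e)}$, and so $H'_j=H_j=0$ on $e$. Thus $H'_j-H_j$ has its support in $O_j$. Extend it to a continuous function on $X$ with support in $O_j$ and norm at most $\delta_n$, and add this to the $j$th coordinate of $F_{n-1}$. Extend each $w_v$ to a continuous function on $X$ supported in an open set of diameter less than $1/n$. Together these functions form an extension $\Psi$ of $(H',w)$.

Take a finite, continuous, non-negative partition of unity $(\psi_l)$ on $X$, subordinate to open sets of diameter less than $1/n$ whose images under $\Psi$ have diameter less than $\delta_n$. Put
\[
u_l(x)=\psi_l(x)\dist(x,G_n),\qquad F_n=(\Psi,(u_l)).
\]
Then (3) holds, and so does (2), because the $u_l$ vanish on $G_n$. We have $\sum w_v=1$ on $G_n$ and $\sum u_l>0$ elsewhere, which gives (G3). Together with (3), this gives (G1).

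For (G2), let $z\in\widehat{F_n(X)}$, and take a probability measure $\mu$ on $X$ with $P(z)=\int P\circ F_n\,d\mu$ for all polynomials $P$. Each $u_l$ is real and $\int u_l^2\,d\mu=(\int u_l\,d\mu)^2$, so $u_l$ is constant on the support $S$ of $\mu$. If all these constants are zero then $S\subseteq G_n$, so $z\in\widehat{F_n(G_n)}$ and Lemma \ref{separate}(iii) applies. Otherwise some $\psi_l$ is positive on $S$. Then $F_n(S)$ has diameter less than $\delta_n$, and $z=\int F_n\,d\mu$ lies in its convex hull. In either case $z$ is at distance at most $\delta_n$ from $F_n(X)$. This completes the stage in case (a).

\medskip
\emph{The limit.} By (1), the $j$th coordinates of the maps $F_n$ converge uniformly to a function $f_j$. The map $(f_1,\dots,f_{N_n})$ is at distance at most $2\delta_{n+1}$ from $F_n$, so it is $n$-good. Let $A$ be the closed unital subalgebra of $C(X)$ generated by the $f_j$. By (G1), it is a uniform algebra on $X$.

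Let $\chi$ be a character on $A$. The point $(\chi(f_j))_{j\le N_n}$ lies in the polynomial hull of the image of $(f_1,\dots,f_{N_n})$. By (G2) there is $x^n\in X$ with $|\chi(f_j)-f_j(x^n)|<1/n$ for $j\le N_n$. So $\chi$ is evaluation at a cluster point of $(x^n)$, and $A$ is natural.

By (2) and (\ref{poly}), each polynomial $P$ in finitely many variables satisfies
\[
|P(F_n(a_k))-P(F_n(b_k))|\le c_k\norm{P\circ F_n}
\]
for all large $n$. Letting $n\to\infty$ gives $\norm{a_k-b_k}_A\le c_k$.

Finally, in case (a), let $E$ be closed and $x\notin E$, and choose $n$ with $1/n<\dist(x,E)$. By (G3), $f_j(x)\ne0$ for some $j$ with $N_{n-1}<j\le N_n$. By (3), $f_j$ vanishes outside $O_j$. This set contains $x$ and has diameter less than $1/n$, so $f_j$ vanishes on $E$. Thus $A$ is regular, and hence normal.
\end{proof}

\section{Classification of spaces}\label{class}

\begin{thm}\label{main}
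Consider either of the following settings.
\begin{itemize}
\item[(a)] $X$ is any compact metric space, $\mathcal A$ is the set of normal uniform algebras on $X$, and $x\sim y$ means that $x$ and $y$ are joined by a path.
\item[(b)] $X$ is a compact metric space of dimension at most one, $\mathcal A$ is the set of natural uniform algebras on $X$, and $x\sim y$ means that $x$ and $y$ are joinable.
\end{itemize}
Let $Z$ be the union of the equivalence classes with more than one point. Then:
\begin{itemize}
\item[(i)] some member of $\mathcal A$ is non-trivial if and only if $Z\ne\emptyset$;
\item[(ii)] some member of $\mathcal A$ is essential if and only if $Z$ is dense;
\item[(iii)] some member of $\mathcal A$ is antisymmetric if and only if every continuous function which is constant on each class is constant;
\item[(iv)] $x$ and $y$ lie in one Gleason part of some member of $\mathcal A$ if and only if $x\sim y$;
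\item[(v)] for every real-valued $h\in C(X)$,
\[
\sup_{A\in\mathcal A}\dist(h,A)=\tfrac12\osc_\sim(h).
\]
\end{itemize}
\end{thm}
\begin{proof}
By Theorem \ref{obstruction}, each $A\in\mathcal A$ contains all continuous functions which are constant on classes, and in particular those which vanish on $Z$. That theorem therefore gives the ``only if'' assertions and the upper bound in (v). If $Z=\emptyset$ the rest is immediate, so assume that $Z\ne\emptyset$.

Let $x\sim y$ with $x\ne y$, and let $0<c<2$. Theorem \ref{construction} gives $A\in\mathcal A$ with $\norm{x-y}_A\le c$, which proves (iv). For this algebra,
\[
|h(x)-h(y)|\le2\dist(h,A)+2c\norm h,
\]
and letting $c\to0$ proves (v).

Now choose a sequence of pairs which is dense in $\{(x,y):x\sim y,\ x\ne y\}$, and let $A$ be the algebra given by Theorem \ref{construction} for this sequence. A real-valued member of $A$ takes equal values at the two points of each pair, and so is constant on each class. This proves (i) and (iii). A point outside the essential set is separated from any other point by a real-valued member of $A$. Hence the essential set contains $Z$, which proves (ii).
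\end{proof}

In setting (a), $Z$ is the union of the arcs in $X$, so we have the first result announced in the introduction. Applying Theorem \ref{construction} to pairs $(a,b_k)$ with $(b_k)$ dense gives the second sentence below.

\begin{cor}\label{arcs}
A compact metric space carries a non-trivial normal uniform algebra if and only if it contains an arc. Every path-connected compact metric space carries an antisymmetric normal uniform algebra with a dense Gleason part.
\end{cor}

The special case $X=[0,1]$ answers Gelfand's question. For plane sets, Shilov's theorem turns out to be the only obstruction to the existence of a non-trivial natural algebra.

\begin{cor}\label{plane}
A compact plane set carries a non-trivial natural uniform algebra if and only if it is not totally disconnected. Every plane continuum with empty interior carries an antisymmetric natural uniform algebra.
\end{cor}
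\begin{proof}
A plane continuum $Y$ with empty interior has dimension at most one, and any two of its points are joinable. By Theorem \ref{main} it carries an antisymmetric natural algebra $A$. A compact plane set $X$ which is not totally disconnected contains such a $Y$ with more than one point, namely a line segment or a component. Then $\{f\in C(X):f|_Y\in A\}$ is natural and non-trivial \cite[Lemma 1.6]{FH}. The converse is Shilov's theorem.
\end{proof}

This settles \cite[Question 1.9]{Izzo} for each plane set individually, and gives negative answers to \cite[Questions 3.4 and 3.5]{FH}. In the latter questions the carpet cannot even be replaced by an arc, as the next consequence of Corollaries \ref{arcs} and \ref{plane} shows.

\begin{ex}
The pseudo-arc carries an antisymmetric natural uniform algebra, but every normal uniform algebra on it is trivial.
\end{ex}

Outside the plane there are connected spaces with the property that Gelfand asked about.

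\begin{ex}\label{rigid}
For each $d\in\N\cup\{\infty\}$ there is a metric continuum of dimension $d$ on which every natural uniform algebra is trivial.
\end{ex}
\begin{proof}
Let $\Sigma$, $s_0$ and $s_1$ be as in Example \ref{sol}. Suppose that $Y$ is a one-dimensional continuum and that $E_0,E_1$ are disjoint, non-empty, closed subsets. We can write $Y$ as a union of closed sets $W_0$ and $W_1$ such that $S=W_0\cap W_1$ is zero-dimensional and $E_i\subseteq W_i\setminus S$. Put
\[
Y'=(W_0\times\{s_0\})\cup(S\times\Sigma)\cup(W_1\times\{s_1\})\subseteq Y\times\Sigma .
\]
This compact set is one-dimensional, by the sum and product theorems. Its projection to $Y$ is onto and has connected fibres, so $Y'$ is a continuum. Its projection to $\Sigma$ equals $s_i$ at all points lying over $E_i$.

Starting from $Y_1=[0,1]$, apply this operation repeatedly to form an inverse sequence $(Y_n)$. When $Y_n$ has been built, choose countably many pairs $(E_0,E_1)$ in it such that each ordered pair of distinct points lies in one of the sets $E_0\times E_1$. By a diagonal enumeration, we can arrange that the operation is applied to the inverse image of each chosen pair at some later stage.

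The limit $X$ is a continuum of dimension at most one which maps onto $[0,1]$, so $\dim X=1$. Any two distinct points of $X$ have distinct images in some $Y_n$, and are therefore sent to $s_0$ and $s_1$ by a continuous map $X\to\Sigma$. The same is then true of any two distinct points of $X^d$, a continuum of dimension $d$ by Hurewicz's theorem on products with one-dimensional factors \cite{Hur}. By Proposition \ref{inv}, no two distinct points of $X^d$ are joinable. Now apply Theorem \ref{obstruction}.
\end{proof}

\section{Open questions}

For natural algebras on spaces of dimension greater than one, our results leave a gap. Two distinct joinable points are necessary for the existence of a non-trivial algebra. By the extension used in Corollary \ref{plane}, it is sufficient that they be joinable within a closed one-dimensional subset.

\begin{question}
Does every compact metric space with two distinct joinable points carry a non-trivial natural uniform algebra?
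\end{question}

Our constructions use infinitely many generators.

\begin{question}
If $X$ is finite-dimensional, can the algebras in Theorem \ref{construction} be chosen to be finitely generated?
\end{question}

By Wilken's theorem, an arc is not sufficient when normality is strengthened to strong regularity.

\begin{question}
Which compact metric spaces carry a non-trivial strongly regular uniform algebra?
\end{question}

\end{document}
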